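# Only finitely many Laplace eigenvalues have a conformally maximal metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every conformal class on a closed surface, we prove that the k-th Laplace eigenvalue has a maximal metric for only finitely many k. Hence the conformal spectrum is eventually an arithmetic progression with difference 8π. We also prove that Λ_k ≤ 8πk + C(2−χ), with an absolute constant C. On tori we show that the last k admitting a maximal metric is not bounded in terms of the topology.

## 1. Introduction

Let $M$ be a closed connected surface, orientable or not, with a conformal class $\mathcal C$. Put
$$\Lambda_k=\Lambda_k(M,\mathcal C)=\sup_{g\in\mathcal C}\lambda_k(g)\operatorname{Area}(g),\qquad \delta_k=\Lambda_k-8\pi k .$$
A *maximal metric* for $\lambda_k$ is a metric $\rho g$ attaining $\Lambda_k$, where $g\in\mathcal C$, $\rho>0$ a.e., and $\rho\in L^p$ for some $p>1$. Conical singularities are thus allowed.

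### Previous results

Nadirashvili–Sire [NS], Petrides [P1, P2] and Karpukhin–Nadirashvili–Penskoi–Polterovich [KNPP1, Theorem 1.1] proved a dichotomy: either $\Lambda_k=\Lambda_{k-1}+8\pi$, or $\lambda_k$ has a maximal metric. It does not say which alternative occurs. The following cases are known.

- For $k=1$ a maximal metric always exists [P1].
- On $S^2$ [KNPP2] and $\mathbb{RP}^2$ [K], the first alternative holds for all $k\ge2$.
- For $k=2$, the first alternative holds on the equilateral torus (Pigazzini [Pi]) and on the tori on the arc $|\tau|=1$ of the modular domain (Kang [Ka]). It fails for some classes of genus two [KNPP1].

To our knowledge, the alternative for large $k$ was not known for any conformal class on any other surface.

Upper bounds linear in $k$ are due to Korevaar [Ko] and Hassannezhad [H]. For orientable surfaces of genus $\gamma$, [KNPP1] gives $\Lambda_k\le8\pi k\lfloor(\gamma+3)/2\rfloor$, and Caniato's spectral inequality [C] gives $\Lambda_k\le16\pi k+8\pi(\gamma-1)$. For the torus of modulus $\tau$, Kang [Ka] proved $\Lambda_k\le 8\pi k+2\pi^2\lceil k/2\rceil/\operatorname{Im}\tau$. In positive genus, all these bounds grow faster than $8\pi k$.

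### New results

Call a metric *tame* if its curvature lies in $[-1,1]$ and its injectivity radius is at least $1$. Let $A(\mathcal C)$ be the infimum of the areas of tame metrics in $\mathcal C$. By scaling, $A$ is finite and locally bounded on moduli space.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $(M,\mathcal C)$:*

*(a) If $k>C\,A(\mathcal C)$, then $\lambda_k$ has no maximal metric and $\Lambda_k=\Lambda_{k-1}+8\pi$.*

*(b) For all $k\geq 1$, $\quad 8\pi k\le\Lambda_k\le 8\pi k+C\,(2-\chi(M))$.*

So there is a last index $k_*$ admitting a maximal metric, and
$$\Lambda_k=\Lambda_{k_*}+8\pi(k-k_*)\qquad\text{for all }k\ge k_* .$$
By (b), the nondecreasing sequence $\sup_{\mathcal C}\Lambda_k-8\pi k$ also has a finite limit. The linear dependence on the genus in (b) is optimal, as one sees by gluing equilateral tori and round spheres.

For a real potential $V$ and an open set $\Omega$, let $\operatorname{ind}(V;\Omega)$ be the index of $\int|du|^2-V|u|^2$ on $H^1_0(\Omega)$. For a harmonic map $\phi$ into a unit sphere we write
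$$V=|d\phi|^2,\qquad E(\Omega)=\int_\Omega V,\qquad \operatorname{ind}(\Omega)=\operatorname{ind}(V;\Omega).$$
Theorem 1 rests on the following estimate and its local version. What matters is that $6\pi<8\pi$; we do not claim that $6\pi$ is optimal.

**Theorem 2.** *For every $\eta>0$ there is $C_\eta$ such that every harmonic map $\phi:(M,\mathcal C)\to S^n$, for any $M$ and $n$, satisfies*
$$(1-\eta)E(M)\le6\pi\operatorname{ind}(M)+C_\eta A(\mathcal C).$$

The threshold in Theorem 1(a) must depend on the conformal class.

**Theorem 3.** *For every $K$ there are a rectangular torus and $k>K$ with $\Lambda_k>\Lambda_{k-1}+8\pi$. In particular, $\lambda_k$ has a maximal metric in that class.*

Ruling out maximizers by comparing energy and index is the strategy of [KNPP2, K]. There it relies on Calabi's theory of harmonic two-spheres. We replace that theory by a local twistor lift into a Hilbert space (§2). We count almost holomorphic sections of the lift (§3), in the spirit of Aharonov–Casher [AC], and convert them into negative directions (§4).

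### Results used

Besides standard elliptic theory and surface geometry, we use the following.

- **(F1)** The sequence $\delta_k$ is nondecreasing, with $\delta_0=0$ [CE].
- **(F2)** If $k=1$ or $\delta_k>\delta_{k-1}$, then $\lambda_k$ has a maximal metric [KNPP1, Theorem 1.1].
- **(F3)** If $W\in L^\infty(M)$, of arbitrary sign, has $\operatorname{ind}(W;M)\le k$, then $\int W\le\Lambda_k$. This is [KNPP1, Theorem 2.7], based on [GNS]. For $k=0$, test with a constant.
- **(F4)** $\Lambda_k(S^2)=8\pi k$ [KNPP2].

We write $D_r=\{|z|<r\}$, $D=D_1$, $\partial=\partial_z$ and $\Delta=4\partial\bar\partial$. Hermitian products are linear in the first argument, and $\|\cdot\|$ is the $L^2$ norm.

## 2. A lift to Hilbert space

Let $\mathcal H=L^2(S^1;\mathbb C^{n+1})$, with normalized measure on $S^1$.

**Lemma 4.** *Let $\phi$ be a harmonic map from a disc to $S^n$, and let $v=|\partial\phi|^2=V/4$. There are a smooth map $\Phi$ into the real unit sphere of $\mathcal H$ and a smooth family $Q(z)$ of orthogonal projections of $\mathcal H$ such that*
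$$\partial\bar\partial\Phi=-v\Phi,\qquad|\partial\Phi|^2=v,\qquad\langle\partial\Phi,\bar\partial\Phi\rangle=0,\tag{1}$$
$$Q\Phi=Q\bar\partial\Phi=0,\qquad Q\partial\Phi=\partial\Phi,\qquad(\bar\partial Q)F=-\langle F,\partial\Phi\rangle\Phi\quad(F\in\mathcal H).\tag{2}$$

*Proof.* We use the associated family of flat connections; see [U]. Put $a=\partial\phi\,\phi^T-\phi\,\partial\phi^T$. The equation $\partial\bar\partial\phi=-v\phi$ gives $\partial\bar a=-\bar\partial a=[a,\bar a]$. These are the integrability conditions for
$$U^{-1}dU=(\lambda-1)a\,dz+(\lambda^{-1}-1)\bar a\,d\bar z,\qquad\lambda\in S^1 .$$
Let $U(z,\lambda)\in SO(n+1)$ be a smooth solution, and set $\Phi(z)=U(z,\cdot)\phi(z)$. Since $a\phi=\partial\phi$ and $\bar a\,\partial\phi=-v\phi$,
$$\partial\Phi=\lambda U\partial\phi,\qquad\bar\partial\Phi=\lambda^{-1}U\bar\partial\phi,\qquad\bar\partial\partial\Phi=-v\Phi .$$
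This gives (1), because $\lambda^2$ has mean zero.

Let $L_j=\mathbb C\phi$ for even $j$ and $L_j=\phi^\perp$ for odd $j$. Let $q$ be the projection onto $\bigoplus_{j\ge1}\lambda^jL_j$, and put $Q=UqU^{-1}$. All but the last identity in (2) are immediate.

From $\bar\partial(\phi\phi^T)=[\bar a,\phi\phi^T]$ we get $\bar\partial q=[\bar a,q]$, hence $U^{-1}(\bar\partial Q)U=[\lambda^{-1}\bar a,q]$. The operator $\lambda^{-1}\bar a$ maps $\lambda^jL_i$ into $\lambda^{j-1}L_{i-1}$. So the commutator vanishes on all these summands except $\lambda L_1$. There it sends $\lambda w$ to $\bar aw=-\langle w,\partial\phi\rangle\phi$. ∎

Taking adjoints in (2) gives $(\partial Q)F=-\langle F,\Phi\rangle\partial\Phi$. Consequently, a function $F$ with $QF=F$ satisfies
$$\partial F=Q\partial F,\qquad\bar\partial F=Q\bar\partial F-\langle F,\partial\Phi\rangle\Phi.\tag{3}$$

## 3. Counting almost holomorphic sections

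Fix $1<\rho\le2$. In §§3–4 we consider a sequence of harmonic maps $\phi_i$ from neighbourhoods of $\overline{D_\rho}$ to spheres of arbitrary dimensions. Omitting the index $i$, we assume
$$m:=\frac{E(D)}{4\pi}=\frac1\pi\int_Dv\longrightarrow\infty,\qquad\lim_{r\uparrow1}\limsup_{i\to\infty}\frac{E(D\setminus D_r)}{m}=0.\tag{4}$$

**Proposition 5.** *For each $\varepsilon\in(0,1)$ there is a complex space of dimension at least $m-o(m)$ consisting of functions $F\in H^1_0(D;\mathcal H)$ with $QF=F$ and $\|Q\bar\partial F\|\le\varepsilon\|F\|$.*

In $L^2(D;\mathcal H)\oplus L^2(D;\mathcal H)$ consider the closed subspaces
$$\mathcal G_0=\{(F,\bar\partial F):F\in H^1_0\},\qquad\mathcal G=\overline{\mathcal G_0+\{(0,h\Phi):h\in L^2(D)\}},\qquad\mathcal N=\mathcal G\ominus\mathcal G_0 .$$
Let $P_0$ and $P$ be the projections onto $\mathcal G_0$ and $\mathcal N$. Note that
$$\mathcal G_0^\perp=\{(\partial g,g):g,\partial g\in L^2\}.$$
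Write $\mathcal D$ for the space of scalar functions $f$ with $\|f\|_{\mathcal D}^2=\|f\|^2+\|\partial f\|^2<\infty$.

Define bounded operators $\iota:L^2(D)\to\mathcal N$ and $\beta:\mathcal G\to L^2(D)$ by
$$\iota h=(1-P_0)(0,h\Phi),\qquad\beta(F,g)=\langle F,\partial\Phi\rangle .$$
The range of $\iota$ is dense. Let $Q$ act on both components. By (2),
$$Q(F,\bar\partial F+h\Phi)=\big(QF,\ \bar\partial(QF)+\langle F,\partial\Phi\rangle\Phi\big).$$
Thus $Q\mathcal G\subset\mathcal G$, and $PQ=\iota\beta$ on $\mathcal G$. We study
$$T=PQ|_{\mathcal N}=\iota\beta|_{\mathcal N},\qquad0\le T\le1 .$$

For a smooth scalar or operator-valued function $X$ on $\overline D$, put
$$M_X(F,g)=(XF,\ Xg+(\bar\partial X)F).$$
This operator preserves $\mathcal G_0$. For scalar $\psi$ we have $PM_\psi\iota=\iota\psi$. Moreover,
$$X\Phi=\Phi\quad\Longrightarrow\quad M_Xx-x\in\mathcal G_0\ \text{ for all }x\in\mathcal G.\tag{5}$$

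### Step 1: $\operatorname{tr}(T-T^2)=o(m)$

Since $Q\mathcal G\subset\mathcal G$, we have $T-T^2=PQP_0QP$. Its trace is $\|PQP_0\|_{HS}^2$. With $B=\bar\partial Q$,
$$PQ(F,\bar\partial F)=-(1-P_0)(0,BF).$$

Let $G=(-\partial\bar\partial)^{-1}$ and $R=(1-\partial\bar\partial)^{-1}\le G$, both with Dirichlet conditions. The kernel of $G$ is $\frac2\pi\log\left|\frac{1-z\bar w}{z-w}\right|$. Let $\Pi$ be the Bergman projection onto antiholomorphic functions.

For $f\in L^2$, the function $Y=-G\partial f\in H^1_0$ satisfies $f-\bar\partial Y=\Pi f$. Hence
$$\|(1-P_0)(0,f)\|^2\le\|G\partial f\|^2+\|\Pi f\|^2=:\langle Kf,f\rangle,$$
where $K$ has a scalar kernel with
$$|K(z,w)|\le C\log\frac4{|z-w|}+\frac1{\pi|1-z\bar w|^{2}} .$$
If $(f_j,\bar\partial f_j)$ is an orthonormal basis of the scalar version of $\mathcal G_0$, then $\sum_j\langle\cdot,f_j\rangle f_j=R$. In terms of the matrix entries of $B$ in an orthonormal basis of $\mathcal H$, this gives
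$$\operatorname{tr}(T-T^2)\le\sum_{p,q}\kappa(B_{pq}),$$
where
$$\kappa(b)=\|K^{1/2}bG^{1/2}\|_{HS}^2=\iint K(z,w)G(z,w)\,b(w)\overline{b(z)} .$$

A Möbius substitution and an angular integration give
$$\int_D\frac{G(z,w)}{|1-z\bar w|^2}\,dA(w)=\frac1\pi\int_D\frac{\log|\zeta|^{-2}}{|1-\bar z\zeta|^2}\,dA(\zeta)\le\frac1\pi\int_D\frac{\log|\zeta|^{-2}}{1-|\zeta|^2}\,dA(\zeta)<\infty .$$
By Schur's test, $\kappa$ is a bounded form on $L^2(D)$. For $r<1$ its kernel is square integrable on $D_r\times D_r$, so it is compact on $L^2(D_r)$. Thus, given $\eta>0$, there are finitely many $\varphi_l\in C_c^\infty(D_r)$ such that
$$\kappa(b)\le\eta\|b\|^2+C\int_{D\setminus D_r}|b|^2+\sum_l\Big|\int\varphi_lb\Big|^2,$$
with $C$ absolute.

The operator $B(z)$ has rank at most one and norm $\sqrt v$. So $\int\varphi_lB$ has trace norm $O(\sqrt m)$. It equals $-\int Q\,\bar\partial\varphi_l$, so its operator norm is $O(1)$. Its squared Hilbert–Schmidt norm is therefore $O(\sqrt m)$. Summing over the entries,
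$$\operatorname{tr}(T-T^2)\le\pi\eta m+C\,E(D\setminus D_r)+O(\sqrt m).$$
The claim follows from (4).

### Step 2: a trace formula

We show, for each fixed $i$, that $T$ is trace class and
$$\operatorname{tr}(PM_\psi T)=\frac1\pi\int_D\psi v\qquad(\psi\in C^\infty(\overline D)).\tag{6}$$
In particular $\operatorname{tr}T=m$. Constants in this step may depend on $i$.

If $\iota h=(F,g)$, then $F\in H^1_0$, $g=\bar\partial F+h\Phi$ and $F=\partial g$. So $F=R\,\partial(h\Phi)$, and $S=\beta\iota$ has kernel
$$S(z,w)=-\partial_wR(z,w)\,\langle\Phi(w),\partial\Phi(z)\rangle .$$
The Green function satisfies $|\partial_wR|\le C/|z-w|$, and $-\partial_wR-\frac1{\pi(w-z)}$ is locally bounded in $D\times D$. By (1),
$$\langle\Phi(w),\partial\Phi(z)\rangle=v(z)(w-z)+O(|w-z|^2).$$
Hence $S(z,w)$ is bounded and continuous on $D\times D$, with $S(z,z)=v(z)/\pi$. It follows that $T^2=\iota S\beta$ is compact. So $T$ is compact, and by Step 1 it is trace class.

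For $\frac12<r<1$, let $J_rf(z)$ be the average of $f$ against a standard mollifier of radius $(1-r)/2$ centred at $rz$. The kernel of $J_r$ is smooth on $\overline D\times\overline D$, so $J_r$ is trace class on $L^2(D)$. Since $\partial J_r=rJ_r\partial$, the $J_r$ are uniformly bounded on $\mathcal D$.

Pairing $\iota h$ with elements $(\partial g,g)$ of $\mathcal G_0^\perp$, and using the maps $g\mapsto\langle g,\Phi\rangle$ and $f\mapsto f\Phi$, we obtain
$$\|\iota h\|\asymp\sup_{\|f\|_{\mathcal D}=1}|\langle h,f\rangle_{L^2}| .$$
Therefore $\widehat J_r\iota=\iota J_r^*$ defines uniformly bounded operators $\widehat J_r$ on $\mathcal N$. They converge strongly to the identity as $r\uparrow1$, because $J_r^*h\to h$ in $L^2$. Since $PM_\psi T=\iota\psi\beta$ is trace class,
$$\operatorname{tr}(PM_\psi T)=\lim_{r\uparrow1}\operatorname{tr}(\iota J_r^*\psi\beta)=\lim_{r\uparrow1}\iint J_r(z,w)\psi(z)S(z,w)=\frac1\pi\int\psi v .$$

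### Step 3: a small operator fixing $\Phi$

We construct smooth operator-valued functions $X$ on $\overline D$ with
$$X\Phi=\Phi,\qquad\int_D\|X\|_{HS}^2+\|\nabla X\|_{HS}^2=o(m).\tag{7}$$
It suffices to obtain the bound $C\tau^2m+o(m)$ for each fixed $\tau\in(0,1)$.

Choose $r<1$ with $E(D\setminus D_r)\le\tau^2m$ for large $i$. Consider the squares $\square$ of a square grid that meet $D_r$. Points have zero capacity. So we can fix a mesh so small that each $\square$ lies in $D$ and admits a smooth function $\psi_\square$, equal to $1$ on $\square$, with $\|\psi_\square\|_{H^1}^2\le\tau^6$. Put $\ell_\square=\int_{\partial\square}|\nabla\Phi|$. By Fubini's theorem we can translate the grid, for each $i$, so that $\sum\ell_\square=O(\sqrt m)$.

*Covering $\Phi(\square)$.* Suppose $z_0\in\square$ and $p=\Phi(z_0)$ has distance more than $\tau$ from $\Phi(\partial\square)$. Then
$$E(\square\cap\{|\Phi-p|<\tau\})\ge\tau^2.\tag{8}$$
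This is the usual monotonicity estimate; we recall the proof. Put $t=|\Phi-p|^2/2$ and $t_0=\tau^2/2$. By (1), $\Delta t=V(1-t)$ and $|\nabla t|^2\le\frac V2t(2-t)$. Hence $\Delta\log t\ge-V/2+4\pi\delta_{z_0}$ as distributions. Let $\Theta=\log(t/t_0)+1-t/t_0$ on $\square\cap\{t<t_0\}$, and $\Theta=0$ elsewhere. Then $\Theta$ has compact support in the interior of $\square$, is $C^{1,1}$ across $\{t=t_0\}$, and satisfies
$$\Delta\Theta\ge4\pi\delta_{z_0}-(\tfrac12+t_0^{-1})V\,1_{\{t<t_0\}} .$$
Integrating over $\square$ gives (8).

Take a maximal $2\tau$-separated set of such points $p$, together with a $\tau$-net of $\Phi(\partial\square)$. Let $p_\square$ be the projection of $\mathcal H$ onto their span. By (8),
$$\operatorname{rank}p_\square\le\tau^{-2}E(\square)+\tau^{-1}\ell_\square+1 .$$
The function $w=(1-p_\square)\Phi$ satisfies $|w|\le2\tau$ on $\square$ and $\Delta w=-Vw$. Integration by parts gives
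$$\int_\square|\nabla w|^2\le4\tau^2E(\square)+2\tau\ell_\square .$$

*Combining the projections.* Define $\Xi(z):\bigoplus_\square\operatorname{ran}p_\square\to\mathcal H$ by $\Xi((x_\square))=\tau^{-1}\sum\psi_\square x_\square$. Put $Y=1-(1+\Xi\Xi^*)^{-1}$. Since $\|(1+\Xi\Xi^*)^{-1}\Xi\|_{op}\le\frac12$, we have $\|Y\|_{HS}\le\|\Xi\|_{HS}$ and $\|\nabla Y\|_{HS}\le\|\nabla\Xi\|_{HS}$. Hence
$$\int_D\|Y\|_{HS}^2+\|\nabla Y\|_{HS}^2\le\tau^4\sum\operatorname{rank}p_\square\le4\pi\tau^2m+O(\sqrt m).$$
Everywhere $0\le Y\le1$, and on $\square$
$$(1-Y)^2\le1-Y\le(1+\tau^{-2}p_\square)^{-1}\le\tau^2+(1-p_\square).$$
Together with the bounds on $w$ and the choice of $r$, this gives
$$\int_D|(1-Y)\nabla\Phi|^2+V|(1-Y)\Phi|^2\le C\tau^2m+O(\sqrt m).$$
By the product rule, $X=Y+(1-Y)\Phi\Phi^*$ satisfies the required bound. Clearly $X\Phi=\Phi$.

### Step 4: proof of Proposition 5

Let $x_j=(F_j,g_j)$ be an orthonormal eigenbasis of $T$, with eigenvalues $\mu_j$. Let $\mathcal J=\{j:\mu_j\ge\frac12\}$. By Steps 1 and 2,
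$$\sum_{j\in\mathcal J}(1-\mu_j)+\sum_{j\notin\mathcal J}\mu_j=o(m),\qquad|\mathcal J|=m+o(m).\tag{9}$$

Fix $r<1$ and $\eta>0$. The restriction $\mathcal D\to L^2(D_r)$ is compact, and $C^\infty(\overline D)$ is dense in $\mathcal D$. So there are finitely many $f_l\in C^\infty(\overline D)$ with
$$\|f\|^2_{L^2(D_r)}\le\eta\|f\|_{\mathcal D}^2+\sum_l|\langle f,f_l\rangle_{\mathcal D}|^2\qquad(f\in\mathcal D).$$
Let $e$ run over an orthonormal basis of $\mathcal H$, and put $y_{l,e}=(\partial f_l\,e,f_le)\in\mathcal G_0^\perp$. By (5), $\langle x_j,y_{l,e}\rangle=\langle x_j,M_X^*y_{l,e}\rangle$. Apply the last display to each component of $g_j$. Bessel's inequality and (7) give
$$\sum_{j\in\mathcal J}\|g_j\|^2_{L^2(D_r)}\le\eta|\mathcal J|+\sum_{l,e}\|M_X^*y_{l,e}\|^2\le\eta m+o(m).$$
As $\eta$ is arbitrary, the left side is $o(m)$.

Now take $\psi\in C_c^\infty(D)$ with $0\le\psi\le1$. By (6), (9) and Cauchy–Schwarz,
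$$\frac1\pi\int\psi v=\sum_j\mu_j\langle M_\psi x_j,x_j\rangle=\sum_{j\in\mathcal J}\int\psi|F_j|^2+o(m).$$
By (4), $\sum_{\mathcal J}\|F_j\|^2\ge m-o(m)$. Hence $\sum_{\mathcal J}\|g_j\|^2=o(m)$, now on all of $D$.

Thus the form $\|g\|^2+\|(1-Q)x\|^2$, where $x=(F,g)$, has trace $o(m)$ on $\operatorname{span}\{x_j:j\in\mathcal J\}$. It is therefore at most $\frac12\varepsilon^2\|x\|^2$ on a subspace of dimension $m-o(m)$. On this subspace
$$\|QF\|^2\ge\tfrac12\|x\|^2,\qquad\|Qg\|\le\varepsilon\|QF\| .$$
Finally, $Q\mathcal G$ is contained in $\{(F',Q\bar\partial F'):F'=QF'\in H^1_0\}$, which is closed by (3). So the functions $QF$ form the required space. ∎

## 4. From sections to negative directions

On $H^1_0(D_\rho;\mathbb C)$ put
$$L(u)=\int|\partial u|^2-v|u|^2,\qquad b(u,u')=\int\partial u\,\bar\partial u'-v\,uu' .$$
The Hermitian form $L$ has index $\operatorname{ind}(D_\rho)$. The bilinear form $b$ is symmetric, and direct expansion gives
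$$L(u+\overline{u'})=L(u)+L(u')+2\operatorname{Re}b(u,u'),\tag{10}$$
$$2b(zu,zu')=b(u,z^2u')+b(u',z^2u).\tag{11}$$

A *pair* is $\xi=(u,F)$ with $u\in H^1_0(D_\rho;\mathbb C)$ and $F=QF\in H^1_0(D_\rho;\mathcal H)$. Put
$$e(\xi)=(\bar\partial u-\langle F,\partial\Phi\rangle)\Phi+Q\bar\partial F,\qquad\omega(\xi)=\partial F+u\,\partial\Phi .$$
By (2) and (3), the decompositions
$$\bar\partial(u\Phi+F)=e(\xi)+u\,\bar\partial\Phi,\qquad\partial(u\Phi+F)=(\partial u)\Phi+\omega(\xi)$$
are orthogonal. The two left sides have equal $L^2$ norms. Hence
$$L(u)=\|e(\xi)\|^2-\|\omega(\xi)\|^2.\tag{12}$$
Also $e(z\xi)=z\,e(\xi)$ and $\omega(z\xi)=z\,\omega(\xi)+F$.

**Lemma 6.** *Let $\varepsilon=10^{-4}$. Let $Z$ be a finite-dimensional space of pairs on which $\|e(\xi)\|\le\varepsilon\|F\|$. Then $k:=\operatorname{ind}(D_\rho)\ge\frac23\dim Z$.*

*Proof.* On $Z$, $F=0$ implies $\bar\partial u=0$ and so $u=0$. Thus $|\xi|^2=\|F\|^2+\|\omega(\xi)\|^2$ defines a Hermitian norm. By the singular value decomposition, there are orthonormal bases $(\xi_j)$ and $(\xi_j')$ of $Z$, with first components $u_j$ and $u_j'$, such that
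$$b(u_j,z^2u_l')=s_j\delta_{jl},\qquad s_j\ge0 .$$

For $\xi=\sum c_j\xi_j$, put $u'=\sum\bar c_ju_j'$. The function $u-\overline{z^2u'}$ depends complex linearly on $\xi$. By (10), (12) and $|z|\le2$,
$$L(u-\overline{z^2u'})\le17\varepsilon^2|\xi|^2-\|\omega(\xi)\|^2-2\sum s_j|c_j|^2 .$$
The left side is nonnegative on a subspace $Z_1\subset Z$ of codimension at most $k$.

Let $p$ be the orthogonal projection onto $\operatorname{span}\{\xi_j:s_j\le\varepsilon\}$. For $\xi\in Z_1$ we obtain $\|\omega(\xi)\|\le5\varepsilon|\xi|$ and $|\xi-p\xi|\le3\sqrt\varepsilon\,|\xi|$. Hence $Z_2=pZ_1$ has dimension at least $\dim Z-k$, and on $Z_2$
$$\|\omega(\xi)\|\le0.04|\xi|,\qquad\|F\|\ge0.99|\xi| .$$

For $\xi\in Z_2$ it follows that $\|\omega(z\xi)\|\ge0.9|\xi|$, so $L(zu)\le-0.8|\xi|^2$ by (12). For any $\xi,\xi'\in Z_2$, (11) gives $|b(zu,zu')|\le\varepsilon|\xi||\xi'|$. By (10),
$$L(zu+\overline{zu'})\le-0.7\,(|\xi|^2+|\xi'|^2).$$
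So the functions $zu+\overline{zu'}$ form a negative subspace of complex dimension $2\dim Z_2$. Hence $k\ge2(\dim Z-k)$. ∎

**Proposition 7.** *Under (4), $\ 6\pi\operatorname{ind}(D_\rho)\ge(1-o(1))E(D)$.*

*Proof.* Take the space of Proposition 5 with $\varepsilon/2$ in place of $\varepsilon$, and extend its elements by zero. For $F$ in it, put $h=\langle F,\partial\Phi\rangle$, so that $\|h\|_{L^1}\le\sqrt{\pi m}\,\|F\|$. Impose the conditions $\int z^jh=0$ for $0\le j<N=\lceil\sqrt m\rceil$.

The Cauchy transform $u_0=\frac1{\pi z}*h\in H^1_{loc}$ solves $\bar\partial u_0=h$. For $|z|\ge\rho'=(1+\rho)/2$ it satisfies $|u_0|\le C(\rho')^{-N}\|h\|_{L^1}$. Fix $\psi\in C_c^\infty(D_\rho)$ equal to $1$ on $D_{\rho'}$. Then $u=\psi u_0$ satisfies $\|\bar\partial u-h\|=o(1)\|F\|$.

For large $i$, the pairs $(u,F)$ satisfy the hypothesis of Lemma 6 and form a space of dimension at least $m-o(m)$. So $\operatorname{ind}(D_\rho)\ge\frac23m-o(m)$, and $E(D)=4\pi m$. ∎

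## 5. Proofs of Theorems 2 and 1(a)

For an open set $\Omega$, let $\Omega^h$ be the set of points whose open $h$-ball lies in $\Omega$.

**Lemma 8.** *For $h,\eta>0$ there is $C(h,\eta)$ such that every finite-energy harmonic map from an open set $\Omega\subset D$ to a sphere satisfies*
$$E(\Omega^h)\le6\pi\operatorname{ind}(\Omega)+\eta E(\Omega)+C(h,\eta).$$

*Proof.* Otherwise there are $(\phi_i,\Omega_i)$ violating the inequality with constant $i$. Then $E_i=E(\Omega_i)\to\infty$. Pass to a subsequence such that the probability measures $1_{\Omega_i}|d\phi_i|^2\,dA/E_i$ converge weakly to $\mu$, and $\Omega_i^h$ converges in Hausdorff distance to a compact set $K$. Then
$$\limsup6\pi\operatorname{ind}(\Omega_i)/E_i\le\mu(K)-\eta .$$

The open $h/2$-neighbourhood $O$ of $K$ lies in $\Omega_i$ for large $i$. By the Vitali–Besicovitch theorem, $O$ contains finitely many disjoint closed discs, each with positive measure and $\mu$-null boundary, of total measure at least $\mu(K)-\eta/2$. After rescaling, (4) holds on each disc. Enlarge the discs slightly, keeping them disjoint and inside $O$. The index is superadditive over disjoint open sets, so Proposition 7 gives
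$$\liminf6\pi\operatorname{ind}(\Omega_i)/E_i\ge\mu(K)-\eta/2,$$
a contradiction. ∎

**Proposition 9.** *Let $g$ be tame, $U\subset M$ open, and $\phi:M\to S^n$ harmonic. For every $\eta>0$,*
$$E(U^1)\le6\pi\operatorname{ind}(U)+\eta E(U)+C_\eta\operatorname{Area}(U).$$

*Proof.* There is an absolute $r_0<1/3$ such that every ball of radius $3r_0$ has a $2$-bi-Lipschitz isothermal chart into $D$. Take a maximal $r_0$-separated set $p_1,\dots,p_N$ in $U^1$. Then $N\le C\operatorname{Area}(U)$, and the balls $B(p_j,3r_0)\subset U$ have bounded overlap.

Let $h<r_0$. By averaging, choose $r_j\in(r_0,2r_0)$ such that the shell $\{|\operatorname{dist}(\cdot,p_j)-r_j|<h\}$ has energy at most $(2h/r_0)E(B(p_j,3r_0))$. The sets
$$\Omega_j=B(p_j,r_j)\setminus\bigcup_{l<j}\overline{B(p_l,r_l)}$$
are disjoint. Every point of $U^1$ outside the shells lies in some $\Omega_j^h$. Apply Lemma 8 in the charts and sum:
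$$E(U^1)\le6\pi\operatorname{ind}(U)+(\eta/2+Ch)E(U)+N\,C(h/2,\eta/2).$$
Now choose $h$ with $Ch\le\eta/2$. ∎

Taking $U=M$ proves Theorem 2.

The next lemma is well known; it goes back to Nadirashvili and El Soufi–Ilias (see [EI]).

**Lemma 10.** *If $\lambda_k$ has a maximal metric, there is a harmonic map $\phi:M\to S^n$ with $E(M)=\Lambda_k$ and $\operatorname{ind}(M)\le k$.*

*Proof.* Let $\rho g$ be maximal, of area $1$. Consider the convex hull of the squares of the normalized $\lambda_k$-eigenfunctions $u$. It is compact in $L^1(\rho\,dv_g)$.

Suppose it does not contain $1$. Then Hahn–Banach gives $f\in L^\infty$ with $\int f\rho=0$ and $\int fu^2\rho<0$ for all such $u$. The metrics $(1+tf)\rho g$ have area $1$. Every eigenvalue branch issuing from $\lambda_k$ has a derivative of the form $-\lambda_k\int fu^2\rho>0$. This contradicts maximality.

So some vector $\phi$ of $\lambda_k$-eigenfunctions has $|\phi|=1$. The eigenvalue equation then gives $|d\phi|^2=\lambda_k\rho$. Thus $\phi$ is weakly harmonic, and it is smooth by Hélein's theorem. Its index is the number of eigenvalues below $\lambda_k$, which is at most $k$. ∎

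*Proof of Theorem 1(a).* Suppose $\lambda_k$ has a maximal metric. By (F1), Lemma 10 and Theorem 2 with $\eta=1/8$,
$$7\pi k\le\tfrac78\Lambda_k\le6\pi k+C\,A(\mathcal C).$$
So $k\le C\,A(\mathcal C)$. For larger $k$, (F1) and (F2) give $\delta_k=\delta_{k-1}$. ∎

## 6. Proof of Theorem 1(b)

Given $k\ge1$, take the least $j\ge1$ with $\delta_j=\delta_k$. By (F1), (F2) and Lemma 10, there is a harmonic map with
$$\operatorname{ind}(M)\le j\le k,\qquad E(M)=8\pi j+\delta_k.\tag{13}$$
By (F4) we may assume $\nu=2-\chi(M)\ge1$. It suffices to prove $E(M)\le8\pi\operatorname{ind}(M)+C\nu$ for every harmonic map to a sphere.

**Cylinders.** We use a cutoff argument that also appears in [Ka]. Let $Z\subset M$ be a cylinder and $\psi\in C_c^\infty(Z)$, with $0\le\psi\le1$. Embed $Z$ conformally in $S^2$. For every function $u$ on $S^2$,
$$\int|d(\psi u)|^2-V\psi^2u^2\le\int_{S^2}|du|^2-(\psi^2V+\psi\Delta\psi)u^2 .$$
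So the form on the right has index at most $\operatorname{ind}(Z)$. By (F3) and (F4),
$$\int\psi^2V\le8\pi\operatorname{ind}(Z)+\int|d\psi|^2.\tag{14}$$

**An adapted metric.** The class $\mathcal C$ contains a tame metric with at most $C\nu$ disjoint flat cylinders of a fixed circumference, whose complement has area at most $C\nu$.

For $\chi\ge0$, scale the constant curvature metric. For $\chi<0$, apply the collar lemma to the hyperbolic metric. There are at most $C\nu$ short geodesics, and their collars are disjoint. Outside the collars the injectivity radius is bounded below. On the collar of a geodesic of length $l$, the metric is
$$\Big(\frac{l}{2\pi\cos(lx/2\pi)}\Big)^2(dx^2+dy^2),\qquad y\in\mathbb R/2\pi\mathbb Z .$$
Within coordinate distance $1$ of the ends, the conformal factor is uniformly bounded above and below, with bounded derivatives. Interpolate it there to the constant $1$, which we keep on the rest of the collar. For a one-sided geodesic, do this equivariantly on the double cover; the flat Möbius band minus its core is a cylinder. Finally, rescale by an absolute constant.

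**Choosing necks.** Let $\eta=1/20$. After trimming, cut each cylinder into bands of length $2$, with energies $e_1,\dots,e_N$. Let $a$ be the least index and $b$ the greatest index such that, respectively,
$$e_a\le\eta\Big(1+\sum_{j<a}e_j\Big),\qquad e_b\le\eta\Big(1+\sum_{j>b}e_j\Big).$$
If both exist and $a<b$, call the union of bands $a,\dots,b$ a *neck*. Let $Z$ then be the open cylinder between the middle circles of bands $a$ and $b$. Otherwise the cylinder has no neck.

In either case, the bands outside the neck, with at most one exception, lie in two runs along which $1+\sum e_j$ grows by a factor at least $1+\eta$ per band. So their number is at most $C\log(2+E')$, where $E'$ is their total energy.

Let $W$ be the complement of the necks, and $U=M\setminus\bigcup\overline Z$. Then $W\subset U^1$. The end bands of all necks have total energy $e\le\eta E(W)+C\nu$, and $E(U)\le E(W)+e$. The logarithmic bound gives
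$$C_\eta\operatorname{Area}(U)\le\eta E(W)+C\nu .$$
Hence Proposition 9 yields
$$(1-3\eta)E(W)\le6\pi\operatorname{ind}(U)+C\nu .$$
By (14), the bands strictly between $a$ and $b$ have energy at most $8\pi\operatorname{ind}(Z)+C$. Adding up,
$$E(M)\le6\pi\,\frac{1+\eta}{1-3\eta}\operatorname{ind}(U)+8\pi\sum_Z\operatorname{ind}(Z)+C\nu\le8\pi\operatorname{ind}(M)+C\nu .\qquad∎$$

## 7. Proof of Theorem 3

Let $\mathbb T_\ell=(\mathbb R/\ell\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$, with coordinates $(x,y)$.

### Inserting a bubble

Let $b$ be large and $0\le\sigma\le1/b$. Interpreting $\sigma=0$ by continuity, put
$$\alpha=\sqrt{1-\sigma^2-b^{-4}},\qquad\theta=\sigma^{-1}\arctan(\sigma/\alpha)=1+O(b^{-2}),\qquad a=b+\theta .$$
We replace the cylinder $|x|\le b$ with potential $\sigma^2$ by the cylinder $|x|\le a$ with potential $\sigma^2+2\alpha^2\operatorname{sech}^2\alpha x$. This has three effects.

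1. The integral of the potential increases by $2\pi(2\theta\sigma^2+4\alpha\tanh\alpha a)=8\pi+O(b^{-4})$.
2. The Dirichlet index changes from $0$ to $1$. Both Dirichlet problems are nondegenerate.
3. After the sign of the data on one boundary circle is reversed, the two Dirichlet-to-Neumann operators differ by $O(e^{-b})$ in $L^2$ operator norm.

To check 2 and 3, consider the Fourier mode $e^{ijy}$. Put $\kappa^2=j^2-\sigma^2$ and $w=\alpha\tanh\alpha x$. If $f$ is an even or odd solution of $f''=\kappa^2f$, its Darboux transform $u=f'-wf$ solves the new equation and has the opposite parity. With $p=f'/f$,
$$\frac{u'}{u}=-w+\frac{\kappa^2-\alpha^2}{p-w}.$$
The old and new Dirichlet-to-Neumann eigenvalues are $p(b)$ and $(u'/u)(a)$.

For $j\ne0$ the new Dirichlet operator is positive, since $-\partial_x^2-2\alpha^2\operatorname{sech}^2\alpha x\ge-\alpha^2$ and $\kappa^2-\alpha^2\ge b^{-4}$. Here $p=\kappa\tanh\kappa x$ or $\kappa\coth\kappa x$. So all four eigenvalues equal $\kappa+O(e^{-b})$, uniformly in $j$.

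For $j=0$ we have $p=\sigma\cot\sigma x$ or $p=-\sigma\tan\sigma x$. In the first case $u=f(p-w)$ has exactly one zero in $(0,a]$, and it is interior. In the second case it has none. This proves 2. Moreover, $f'-\alpha f$ is a multiple of $f(\cdot-\theta)$, so $(u'/u)(a)=p(b)+O(e^{-b})$. Reversing the sign on one circle exchanges the parities, which proves 3.

The index on the torus is the sum of two terms. One is the Dirichlet index of the cylinder. The other is the index of the exterior form with the Dirichlet-to-Neumann form added. So, once we add $Ce^{-b}\int_\Gamma u^2$ to the quadratic form, where $\Gamma$ is the boundary of the inserted cylinder, **an insertion raises the index by at most one and exchanges periodic and antiperiodic conditions in $x$.**

The added term changes the conclusion of (F3) only by $O(e^{-b})$. Indeed, if $\Gamma_h$ is a collar of width $h$, then $\int_\Gamma u^2\le h^{-1}\int_{\Gamma_h}u^2+o(1)\|u\|_{H^1}^2$ as $h\to0$. Apply (F3) to the resulting bounded potentials and let $h\to0$.

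### A lower bound

The potential $(\pi/\ell)^2$ has index $0$ on antiperiodic functions on $\mathbb T_\ell$, and integral $2\pi^3/\ell$. Insert one bubble with $b=\ell/10$. By (F3),
$$\delta_1(\mathbb T_{\ell+2\theta})\ge2\pi^3/\ell-C\ell^{-4}.\tag{15}$$

### The contradiction

Suppose Theorem 3 fails for some $K\ge1$. Then $\delta(\ell):=\delta_K(\mathbb T_\ell)=\sup_k\delta_k(\mathbb T_\ell)$ for all $\ell$. From now on $\ell$ is large, and constants may depend on $K$.

Take $\phi$ and $j\le K$ as in (13). By Theorem 1(b), the energy of $\phi$ is bounded. By the multiplicity bound for Schrödinger operators on surfaces [B], we may assume that the target dimension is bounded too.

So there is a subcylinder of length comparable to $\ell$ whose energy is below the small-energy threshold. By the exponential decay of angular energy on such cylinders [Pa], its middle half $I$ has length at least $c\ell$ and satisfies $\int_I|\phi_y|^2\le Ce^{-c\ell}$.

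The Hopf differential is constant on a torus, so $V=c_0+2|\phi_y|^2$ for some constant $c_0$. Put $\sigma^2=\max(c_0,0)$. Then $V\ge\sigma^2$ everywhere, and
$$\int_I(V-\sigma^2)\le Ce^{-c\ell}.$$
Since the index is at most $K$, we have $\sigma\le C/\ell$.

Cut the torus along the middle circle of $I$, and apply (14) with a cutoff that varies only on $I$. This gives $\delta(\ell)\le C/\ell$. In particular $\delta(\ell)\to0$ as $\ell\to\infty$.

Next, lower $V$ to $\sigma^2$ on $I$. This does not increase the index. Insert two bubbles in disjoint parts of $I$, with $b=c'\ell$ for a small constant $c'$. We obtain a periodic problem on $\mathbb T_{\ell+4\theta}$ of index at most $j+2$. By (F3),
$$\delta(\ell+4\theta)\ge\delta_{j+2}(\mathbb T_{\ell+4\theta})\ge\delta(\ell)-C\ell^{-4}.$$
Iterate this inequality. Each step increases $\ell$ by at least $1$, and $\delta$ tends to $0$. Hence $\delta(\ell)\le C\ell^{-3}$ for all large $\ell$, which contradicts (15). ∎
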